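\documentclass{amsart}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\cC}{\mathcal C}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\Conv}{\operatorname{Conv}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Extremal metrics on toric Sasaki manifolds]
{Deformations of Reeb fields and extremal metrics on toric Sasaki manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Futaki, Ono and Wang proved that a compact toric Sasaki manifold with $c_1^B>0$ and
$c_1(D)=0$ becomes Sasaki-Einstein after a deformation of the Reeb field. In this paper we
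study what happens without these two assumptions. We prove that every compact toric Sasaki
manifold carries an extremal Sasaki metric after a deformation of the Reeb field.
The scalar curvature can be made constant under a pinching condition on the moment cone
which is weaker than their assumptions. We further show that it cannot be made constant in
general, by exhibiting simply connected toric Sasaki $5$-manifolds on which no Reeb field
admits a toric Sasaki metric of constant scalar curvature.
\end{abstract}

\keywords{Sasaki manifold, extremal metric, toric geometry, K-stability}
\subjclass[2020]{Primary 53C25, Secondary 53C55, 14M25}

\maketitle

\section{Introduction}

A Sasaki structure can be deformed in two ways without changing the complex structure of
its cone. One can move the transverse K\"ahler form in its basic class, and one can move the
Reeb field. The second kind of deformation gives a freedom which a polarized K\"ahler
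manifold does not have. In this paper we ask how far this freedom removes the obstructions to
canonical metrics on a compact toric Sasaki manifold $S$ of dimension $2m+1$.
All Sasaki structures below are invariant under the given $(m+1)$-dimensional torus.

Let $c_1^B$ be the basic first Chern class and $D$ the contact bundle. Assuming $c_1^B>0$ and
$c_1(D)=0$, Futaki, Ono and Wang (\cite{FOW}, Theorems 1.1 and 1.2) proved that $S$ carries a
Sasaki-Ricci soliton, and that for a suitable Reeb field the soliton is Sasaki-Einstein. The two
assumptions are forced by these equations. Without them the natural substitutes are the
metrics of constant scalar curvature and the {\it extremal} Sasaki metrics of Boyer, Galicki
and Simanca (\cite{BGS}), for which the gradient of the scalar curvature is transversely
holomorphic. If $c_1^B$ is a positive multiple of the basic K\"ahler class, then a metric of
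constant scalar curvature is Sasaki-Einstein up to a transverse homothety.

The moment cone of $S$ is written as
$$\cC=\{x\in\g^*\ |\ l_j(x)\ge0,\ j=1,\dots,d\},$$
where $\g$ is the Lie algebra of the torus and the $l_j\in\g$ are the primitive inward normals
of the facets. The possible Reeb fields are the interior points of the dual cone
$\cC^*=\sum_j\R_{\ge0}\,l_j$. Our main result needs no assumption on Chern classes or on the
dimension.

\begin{theorem}\label{main}
Every compact toric Sasaki manifold admits an extremal Sasaki structure after a deformation
of the Reeb field. The Reeb field can be chosen quasi-regular, and with direction arbitrarily
close to any given edge of $\cC^*$.
\end{theorem}

By the openness theorem of \cite{BGS2} the nearby Reeb fields, among them irregular ones,
also carry extremal metrics. The assumptions of \cite{FOW} give a point $\gamma$ at which all
the $l_j$ take the same positive value (\cite{FOW}, section 6). So the next result contains
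their existence theorem for Sasaki-Einstein metrics.

\begin{theorem}\label{pinch}
Let $S$ be a compact toric Sasaki manifold of dimension $2m+1$. If there is
$\gamma\in\g^*$ with $m\le l_j(\gamma)\le m+1$ for all $j$, then $S$ admits a Sasaki structure
of constant scalar curvature after a deformation of the Reeb field.
\end{theorem}

The statement one would most like is that constant scalar curvature can always be achieved.
There is good evidence for it. Legendre (\cite{Leg}) showed that some Reeb field always has
vanishing Futaki invariant, and she proved the statement when $m=2$ and $d=4$. It is true in
dimension three. However, it fails in dimension five.

\begin{theorem}\label{example}
For an integer $c\equiv3\pmod 6$, $c\ge9$, let $S_c$ be the toric Sasaki $5$-manifold whose
moment cone has the eight normals
$$(1,\pm1,0),\qquad(1,0,\pm1),\qquad(c,\,\pm(c-3),\,\pm(c-1)).$$
Then $S_c$ is simply connected. If $c$ is sufficiently large, then $S_c$ has no toric Sasaki
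metric of constant scalar curvature, whatever the Reeb field.
\end{theorem}

Thus ``extremal'' in Theorem \ref{main} cannot be replaced by ``of constant scalar
curvature''. We do not construct examples of higher dimension, and we do not decide whether
$c_1^B>0$ alone implies the conclusion of Theorem \ref{pinch}.

\begin{corollary}\label{cor}
Let $M$ be a projective toric manifold of complex dimension $m$ with toric divisors $D_j$, and
let $\mathcal L=\sum_jh_jD_j$ be ample. Then the unit circle bundle of $\mathcal L^{-1}$ carries a toric
extremal Sasaki metric. If $0<mh_j\le(m+1)h_k$ for all $j,k$, it carries one of constant scalar
curvature.
\end{corollary}

The first assertion holds even when $c_1(\mathcal L)$ contains no extremal K\"ahler metric, as in
the examples of Donaldson (\cite{Do02}).

The theorem of \cite{FOW} has been extended to singular cones by Berman (\cite{Ber}) and to
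metrics with cone angles by de Borbon and Legendre (\cite{dBL}). For smooth metrics with
$c_1(D)\neq0$, the existence results known to us concern special families, such as the
quadrilaterals of \cite{Leg} and the admissible projective bundles of Boyer, Huang, Legendre
and T{\o}nnesen-Friedman (\cite{BHLT2}). The latter paper also shows that Theorem \ref{main}
fails for general Sasaki manifolds. Problem 2 of \cite{BHLT1} asks whether the existence of an
extremal Reeb field implies the existence of one with constant scalar curvature. It is
answered negatively in \cite{BHLT2} by non-toric examples. Theorems \ref{main} and
\ref{example} give toric ones.

For a fixed Reeb field, the existence of extremal metrics is related to properness and to
stability by the work of He (\cite{He}) and He and Li (\cite{HL}), which builds on the
estimates of Chen and Cheng (\cite{CC}); see also \cite{JP}. We use He's estimates. What is new
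here is that a stable Reeb field always exists. If the Reeb field is close to $l_1$, then
its polytope is close to a pyramid whose base carries almost all of the boundary measure, and
we show that stability is inherited from the base. This allows an induction on the dimension.
The argument is an adiabatic limit in spirit (cf.\ \cite{Fine}), but it is carried out on
convex functions in the framework of \cite{Do02}. Theorem \ref{pinch} is a short combination
of ideas of Legendre (\cite{Leg}) and of Zhou and Zhu (\cite{ZZ}). The idea of destabilizing a
polygon by concentrating its boundary measure comes from \cite{Do02}. In
Theorem \ref{example} this has to be achieved for all Reeb fields at once.

The plan of the paper is as follows. In section 2 we recall the description of toric Sasaki
metrics by polytopes and define stability. In section 3 we carry out the induction and prove
Theorem \ref{main}. In section 4 we prove Theorem \ref{pinch} and Corollary \ref{cor}, and in
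section 5 we prove Theorem \ref{example}. The Appendix derives existence from stability.

\section{Toric Sasaki manifolds and labelled polytopes}

In this section we collect the facts on toric Sasaki manifolds which we need. References are
\cite{Ler}, \cite{MSY}, \cite{Ab} and \cite{Leg}; a summary is in section 2 of \cite{LST}.

\begin{definition}
A labelled cone is a polyhedral cone $\cC=\{l_1\ge0,\dots,l_d\ge0\}$ with non-empty interior and
containing no line, together with the linear functions $l_j$, one for each facet. We require
that the $l_j$ vanishing at any given point of $\cC\setminus\{0\}$ are linearly independent.
A Reeb field for $\cC$ is a linear function which is positive on $\cC\setminus\{0\}$.
\end{definition}

A facet of a labelled cone is again a labelled cone. Its labels are the restrictions of
those other $l_j$ which vanish at some non-zero point of it. Compact toric Sasaki manifolds
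correspond to the {\it good} labelled cones, for which the $l_j$ vanishing at any non-zero
point form part of a basis of the integral lattice. Every Reeb field for $\cC$ is the Reeb field
of a toric Sasaki structure with the same complex cone.

Let $\dim\cC=m+1$ and let $\xi$ be a Reeb field. Then $P=P_\xi=\cC\cap\{\xi=1\}$ is a simple
$m$-dimensional polytope with facets $F_j=P\cap\{l_j=0\}$. We fix a Lebesgue measure $dx$, and
define measures $dv$ on $P$ and $d\sigma$ on $\p P$ by
$$dv\wedge d\xi=\pm dx,\qquad d\sigma\wedge dl_j=\pm dv\quad\text{on }F_j.$$
For another Reeb field $\zeta$, the map $x\mapsto x/\zeta(x)$ from $P_\xi$ to $P_\zeta$ pulls
back the two measures to
\begin{equation}\label{proj}
\zeta^{-m-1}dv\qquad\text{and}\qquad\zeta^{-m}d\sigma.
\end{equation}
For an interior point $x_0$ of $P$ we have the formula
\begin{equation}\label{polar}
\int_Pf\,dv=\sum_jl_j(x_0)\int_{F_j}\int_0^1f(x_0+t(x-x_0))\,t^{m-1}dt\,d\sigma(x).
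\end{equation}

The toric Sasaki structures with Reeb field $\xi$ correspond to {\it symplectic potentials} $u$
on $P$, modulo affine functions. These are the functions such that $u-\sum_jl_j\log l_j$ is smooth
on $P$ and the Hessian of $u$ is positive definite in the interior of $P$ and of each face. Up to
a positive constant factor, the transverse scalar curvature is
$$R(u)=-\sum_{i,j}\frac{\p^2u^{ij}}{\p x_i\p x_j},\qquad(u^{ij})=(u_{ij})^{-1}.$$
The structure is extremal if and only if $R(u)$ is affine. If $f$ is smooth on $P$, or is a
symplectic potential, then (\cite{Do02})
\begin{equation}\label{parts}
\int_P\sum_{i,j}u^{ij}f_{ij}\,dv=\int_{\p P}f\,d\sigma-\int_PR(u)f\,dv.
\end{equation}
Let $A$ be the unique affine function such that
$$L(f)=\int_{\p P}f\,d\sigma-\int_PAf\,dv$$
vanishes for all affine $f$. By \eqref{parts} the extremal equation is $R(u)=A$.

Let $\Conv(P)$ be the set of lower semicontinuous convex functions $f:P\to\R\cup\{+\infty\}$
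which are integrable on $\p P$. Such a function is finite in the interior, and its boundary
values are its limits along segments from the interior. We say that $f$ is {\it normalized} at an
interior point $x_0$ if $f\ge f(x_0)=0$. This can be arranged by subtracting an affine
function, and then
\begin{equation}\label{radial}
f(x_0+t(x-x_0))\le t f(x),\qquad x\in P,\quad 0\le t\le1.
\end{equation}
In particular $f$ is integrable on $P$, by \eqref{polar}.

\begin{definition}
The Reeb field $\xi$, or the labelled polytope $P_\xi$, is stable if $L(f)>0$ for every
$f\in\Conv(P_\xi)$ which is not affine.
\end{definition}

Stability does not change when $\xi$ or $dv$ is multiplied by a positive constant. The next
result follows from \cite{He} by standard arguments, which we give in the Appendix.

\begin{proposition}\label{exist}
Let $S$ be a compact toric Sasaki manifold and $\xi$ a stable Reeb field. Then $R(u)=A$ has a
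solution, so that $S$ has an extremal Sasaki structure with Reeb field $\xi$.
\end{proposition}

We shall use Donaldson's compactness argument for varying polytopes.

\begin{lemma}\label{compact}
Let $P_k\subset P$ be $m$-dimensional polytopes converging to $P$ in the Hausdorff sense. Let
$f_k\in\Conv(P_k)$ be normalized at an interior point $x_0$ of $P$, with bounded integrals over
$\p P_k$ for the Euclidean measure. Then, after passing to a subsequence, there is a lower
semicontinuous convex function $f\ge f(x_0)=0$ on $P$ such that
\begin{enumerate}
\item $f_k\to f$ locally uniformly in the interior of $P$;
\item $f_k\to f$ in $L^1(P)$, where $f_k$ is extended by zero;
\item $\liminf f_k(x_k)\ge f(x)$ whenever $x_k\in P_k$ and $x_k\to x$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{radial} and integration along rays from $x_0$, the integral of $f_k$ over the complement
of $x_0+\rho(P_k-x_0)$ in $P_k$ is at most $C(1-\rho)$ for $0\le\rho<1$. Taking $\rho=0$ we see
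that the convex functions $f_k$ are locally bounded in the interior. So a subsequence
satisfies (1), and the same estimate with $\rho$ near $1$ gives (2). We extend $f$ to $\p P$ by
radial limits. For $t<1$ we have
$$f_k(x_k)\ge f_k(x_0+t(x_k-x_0))\longrightarrow f(x_0+t(x-x_0)),$$
and (3) follows by letting $t\to1$.
\end{proof}

\section{Reeb fields near the boundary of the dual cone}

In this section we prove Theorem \ref{main}. The main step is the following.

\begin{theorem}\label{step}
Let $\cC$ be a labelled cone of dimension $m+1\ge3$, and let $F=\cC\cap\{l_1=0\}$. Let $\xi'$ be
a linear function whose restriction to $F$ is a stable Reeb field for $F$. Then $\xi'+Nl_1$ is
a stable Reeb field for $\cC$ for all sufficiently large $N$.
\end{theorem}

We begin with an inequality in one variable. For $m\ge1$ put
$$G(z)=z(1-z)^{m+1},\qquad g(z)=(m+1)\big((m+2)z-2\big),\qquad z_*=\frac2{m+2}.$$
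Then $G''=(1-z)^{m-1}g$, which is negative on $[0,z_*)$ and positive on $(z_*,1)$. Define
$$I(\varphi)=\varphi(0)+\int_0^1\varphi\,G''\,dz.$$
Since $G(0)=G(1)=G'(1)=0$ and $G'(0)=1$, the functional $I$ vanishes on affine functions.

\begin{lemma}\label{one}
Let $\varphi$ be a finite convex function on an interval $[0,b)$, $z_*<b\le1$, and let $\chi$ be the
affine function which agrees with $\varphi$ at $0$ and at $z_*$. Then $(\varphi-\chi)G''\ge0$.
In particular, if $b=1$ then $I(\varphi)\ge0$, with equality only when $\varphi$ is affine.
\end{lemma}

\begin{proof}
By convexity $\varphi\le\chi$ on $[0,z_*]$ and $\varphi\ge\chi$ on $[z_*,b)$. If $b=1$ then
$I(\varphi)=I(\varphi-\chi)=\int_0^1(\varphi-\chi)G''dz$.
\end{proof}

\begin{corollary}\label{segment}
Every labelled segment is stable.
\end{corollary}

\begin{proof}
Let $P=[0,1]$, with masses $\sigma_0,\sigma_1>0$ at the ends. For $m=1$ the function $G''$ is
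affine. Hence $L(\varphi)=\sigma_0I(\varphi)+\sigma_1I(\varphi(1-\cdot))$ by the uniqueness of $A$.
\end{proof}

From now on $m\ge2$, and we use the notation of Theorem \ref{step}. Choose a vector $e$ with
$$l_1(e)=1,\qquad\beta_j:=-l_j(e)>0\quad(j\ge2).$$
It is obtained from any vector with $l_1=1$ by subtracting a large multiple of a relative
interior point of $F$. Adding a multiple of $l_1$ to $\xi'$ only shifts $N$, so we may assume
$\xi'(e)=0$. The projection along $e$ onto $W=\{l_1=0\}$ maps $\cC$ into $F$. Hence
$\xi'+\e^{-1}l_1$ is a Reeb field for every $\e>0$.

The same projection identifies the hyperplane $\{\xi'+\e^{-1}l_1=1\}$ with $W$. On $W$ put
$z=1-\xi'$. The polytope of $\xi'+\e^{-1}l_1$ becomes
$$P_\e=\{x\in W\ |\ z\ge0,\ \ l_j(x)-\e\beta_jz\ge0\ \ (j\ge2)\},$$
with labels $\e z$ and $l_j-\e\beta_jz$. Let $E=W\cap\{\xi'=1\}$ and $Q=F\cap E$. By assumption
$Q$ is stable. As $\e\to0$ the polytopes $P_\e$ increase to the pyramid
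$$P_0=\{(1-z)y\ |\ y\in Q,\ 0\le z\le1\}$$
with base $Q$ and apex $0$; more precisely, they converge to it from inside in the Hausdorff sense.

We use one Lebesgue measure $dv$ on $W$ for all $\e$, and write $dv=(1-z)^{m-1}dz\,dv'(y)$.
Let $d\sigma'$ be the corresponding measure on $\p Q$. On the facet $Q$ of $P_\e$ we have
$d\sigma=\e^{-1}dv'$. Let $\p'P_\e$ be the union of the other facets. There $d\sigma$ is
uniformly comparable with the Euclidean measure, because $l_j|_W\ne0$ for $j\ge2$. On
$\p'P_0$ we have $d\sigma=(1-z)^{m-2}dz\,d\sigma'$. The functional $L$ of $P_\e$ can be
written as
\begin{equation}\label{Le}
L_\e(f)=\frac1\e B_\e(f)+\int_{\p'P_\e}f\,d\sigma-\int_{P_\e}a_\e f\,dv,
\end{equation}
where $a_\e$ is an affine function and
$$B_\e(f)=\int_Qf\,dv'+\int_{P_\e}f\,g(z)\,dv\qquad(\e\ge0).$$
Note that
\begin{equation}\label{B0}
B_0(f)=\int_QI\big(z\mapsto f((1-z)y)\big)\,dv'(y).
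\end{equation}

The difficulty is that $P_\e$ differs from $P_0$ by an amount of order $\e$, while $B_\e$ is
multiplied by $1/\e$. To deal with this we fill $P_\e$, except for a small cap, by straight
segments adapted to its facets. Put
$$Q_\tau=\{y\in E\ |\ l_j(y)\ge\tau\beta_j\ \ (j\ge2)\}.$$

\begin{lemma}\label{collar}
There are a smooth compactly supported vector field $\nu$ on $E$ and $\tau_0>0$ with the following
properties for $0\le\tau\le\tau_0$. The map $y\mapsto y+\tau\nu(y)$ is a diffeomorphism of $E$ which
sends $Q$ onto $Q_\tau$. Its Jacobian $J(\tau,y)$ lies between $1/2$ and $2$. Near the facet
$\{l_j=0\}$ of $Q$ we have $l_j(\nu)=\beta_j$.
\end{lemma}

\begin{proof}
Let $y_0\in Q$. The $l_j|_W$ which vanish at $y_0$, together with $\xi'|_W$, are linearly
independent. So there is a constant vector field on $E$ satisfying $l_j(\nu)=\beta_j$ for these
$j$. We use it on a neighborhood of $y_0$ where the remaining $l_j$, $j\ge2$, have a positive lower
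bound. Patching by a partition of unity we obtain $\nu$, a compact neighborhood $U$ of $Q$ and
$\delta>0$ such that $l_j(\nu(y))=\beta_j$ whenever $y\in U$ and $l_j(y)<\delta$.

For small $\tau$ the map is a diffeomorphism of $E$ with Jacobian close to $1$, and it sends no
point outside $U$ into $Q$. For $y\in U$ the number $l_j(y+\tau\nu(y))-\tau\beta_j$ equals $l_j(y)$
if $l_j(y)<\delta$, and is positive otherwise. Thus $y+\tau\nu(y)\in Q_\tau$ if and only if $y\in Q$.
\end{proof}

The slice of $P_\e$ at height $z<1$ is $(1-z)Q_\tau$, where $\tau=\e z/(1-z)$. We have
$\tau\le\tau_0$ exactly when $z\le z_\e:=\tau_0/(\tau_0+\e)$. We take $\e$ so small that
$z_\e>z_*$. By Lemma \ref{collar} the map
$$\Phi_\e(z,y)=(1-z)y+\e z\,\nu(y)$$
is a diffeomorphism of $[0,z_\e]\times Q$ onto $P_\e\cap\{z\le z_\e\}$. It is affine in $z$.
Near the $j$-th facet of $Q$ it pulls back the label $l_j-\e\beta_jz$ to $(1-z)l_j(y)$. Therefore
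\begin{equation}\label{jac}
\Phi_\e^*dv=(1-z)^{m-1}J(\tau,y)\,dz\,dv',\qquad
\Phi_\e^*d\sigma=(1-z)^{m-2}J(\tau,y)\,dz\,d\sigma',
\end{equation}
the latter on $[0,z_\e]\times\p Q$. The remaining cap $P_\e\cap\{z\ge z_\e\}$ is a convex set of
diameter $O(\e)$. So its volume is $O(\e^m)$, and its boundary has measure $O(\e^{m-1})$.

For $f\in\Conv(P_\e)$ we define three functions on $Q$ by
$$f^0(y)=f(y),\qquad f^*(y)=f(\Phi_\e(z_*,y)),\qquad\widehat f=f^0+\frac{f^*-f^0}{z_*}.$$
We also put $k(z)=zG''(z)/(1-z)$, which is bounded since $m\ge2$, and
$$\kappa=\int_0^1z\,k(z)\,dz,\qquad K=\kappa\int_Q\dv\nu\,dv'.$$

\begin{lemma}\label{key}
There are numbers $\delta_\e\to0$ such that every non-negative $f\in\Conv(P_\e)$ satisfies
\begin{equation}\label{lower}
\frac1\e B_\e(f)\ge\kappa\int_Q\widehat f\,\dv\nu\,dv'-\delta_\e\int_Q(f^0+f^*)\,dv'.
\end{equation}
If $f$ is a fixed affine function on $W$, then $\e^{-1}B_\e(f)\to Kf(0)$.
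\end{lemma}

\begin{proof}
The function $\varphi_y(z)=f(\Phi_\e(z,y))$ is convex in $z$. By \eqref{jac},
\begin{equation}\label{split}
B_\e(f)=\int_Q\Big(\varphi_y(0)+\int_0^{z_\e}\varphi_yG''J\,dz\Big)dv'
+\int_{P_\e\cap\{z>z_\e\}}fg\,dv.
\end{equation}
If $f\ge0$, the last term is non-negative because $z_\e>z_*$. Let $\chi_y$ be the affine function
agreeing with $\varphi_y$ at $0$ and $z_*$, so that $\chi_y(1)=\widehat f(y)$. Since $J>0$,
Lemma \ref{one} shows that the first term does not increase when $\varphi_y$ is replaced by $\chi_y$.

For an affine function $\chi$ we have $I(\chi)=0$, and hence
$$\frac1\e\Big(\chi(0)+\int_0^{z_\e}\chi G''J\,dz\Big)
=\int_0^{z_\e}\chi\,k\,\frac{J-1}\tau\,dz-\frac1\e\int_{z_\e}^1\chi G''dz.$$
The last term is $O(\e^{m-1})\max_{[0,1]}|\chi|$. We have $(J-1)/\tau=\dv\nu(y)+O(\tau)$ uniformly
in $y$. Moreover $\tau\le\tau_0$ on $[0,z_\e]$, and $\tau\to0$ for each fixed $z<1$. By dominated
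convergence the right hand side equals
$$\dv\nu(y)\int_0^1\chi k\,dz+o(1)\max_{[0,1]}|\chi|,$$
uniformly in $y$ and $\chi$. Now $\int_0^1(1-z)k\,dz=I(z)=0$. Writing
$\chi=(1-z)\chi(0)+z\chi(1)$ we get $\int_0^1\chi k\,dz=\kappa\chi(1)$. Since
$\max|\chi_y|\le C(f^0(y)+f^*(y))$, this proves \eqref{lower}.

If $f$ is affine, then $\varphi_y=\chi_y$, the last term of \eqref{split} is $O(\e^m)=o(\e)$, and
$\widehat f(y)=f(\e\nu(y))\to f(0)$ uniformly. The second assertion follows.
\end{proof}

\begin{lemma}\label{limit}
The affine functions $a_\e$ converge to an affine function $a_0$. Put
$$M(f)=Kf(0)+\int_{\p'P_0}f\,d\sigma-\int_{P_0}a_0f\,dv.$$
Then $M$ vanishes on affine functions. If $f((1-z)y)=(1-z)\alpha(y)+zb$ with $b\in\R$ and
$\alpha\in\Conv(Q)$, then $M(f)=\frac1mL_Q(\alpha)$, where $L_Q$ is the functional $L$ of $Q$.
\end{lemma}

\begin{proof}
Let $f$ be affine. Since $L_\e(f)=0$, Lemma \ref{key}, \eqref{jac} and the estimate of the cap give
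$$\int_{P_\e}a_\e f\,dv\longrightarrow Kf(0)+\int_{\p'P_0}f\,d\sigma.$$
The $L^2(P_\e)$ inner products on the space of affine functions converge to that of $L^2(P_0)$.
Hence $a_\e$ converges, and $M$ vanishes on affine functions.

For the last assertion we may therefore assume $b=0$. Then
$$M(f)=\frac1m\int_{\p Q}\alpha\,d\sigma'-\int_Q\alpha(y)\Big(\int_0^1r^ma_0(ry)\,dr\Big)dv'(y).$$
The inner integral is affine in $y$. If $\alpha$ is affine then so is $f$, and the expression
vanishes. These two properties characterize $\frac1mL_Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{step}]
Suppose that the theorem is false. Then along a sequence $\e\to0$ there are non-affine
$f_\e\in\Conv(P_\e)$ with $L_\e(f_\e)\le0$. We normalize them at a fixed interior point of $P_0$,
and scale them so that
\begin{equation}\label{norm}
\int_Qf_\e\,dv'+\int_{\p'P_\e}f_\e\,d\sigma=1.
\end{equation}
Let $f$ be the limit of a subsequence given by Lemma \ref{compact}. By part (3) of that lemma,
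\eqref{jac} and Fatou's lemma,
\begin{equation}\label{fatou}
\int_Qf\,dv'\le\liminf\int_Qf_\e\,dv',\qquad
\int_{\p'P_0}f\,d\sigma\le\liminf\int_{\p'P_\e}f_\e\,d\sigma.
\end{equation}

First we determine the shape of $f$. Since $a_\e$ is bounded, \eqref{Le} gives
$B_\e(f_\e)\le C\e$. By \eqref{B0}, Lemma \ref{one}, \eqref{fatou} and the $L^1$ convergence,
$$0\le B_0(f)\le\liminf B_\e(f_\e)\le\limsup B_\e(f_\e)\le0.$$
It follows that
\begin{equation}\label{base}
\int_Qf_\e\,dv'\longrightarrow\int_Qf\,dv',
\end{equation}
and that $z\mapsto f((1-z)y)$ is affine on $[0,1)$ for almost every $y\in Q$. For $y$ in the
interior of $Q$ its limit as $z\to1$ is $f(0)$. Hence $f(0)$ is finite and
\begin{equation}\label{ruled}
f((1-z)y)=(1-z)f(y)+zf(0)
\end{equation}
for almost every $y$. For fixed $z$ both sides are convex and lower semicontinuous in $y$, so
\eqref{ruled} holds for all $y\in Q$. By \eqref{fatou} the function $\alpha=f|_Q$ lies in $\Conv(Q)$.

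Next we show that $\widehat{f_\e}\to f(0)$ in $L^1(Q)$. By Lemma \ref{compact} (3) and
dominated convergence, $\max(\alpha-f_\e^0,0)\to0$ in $L^1(Q)$. Together with \eqref{base} this
gives $f_\e^0\to\alpha$ in $L^1(Q)$. The functions $f_\e^*$ converge to
$(1-z_*)\alpha+z_*f(0)$ in the interior of $Q$. For a fixed small $h>0$, convexity gives
$$0\le f_\e^*(y)\le\frac1{2h}\int_{z_*-h}^{z_*+h}f_\e(\Phi_\e(z,y))\,dz.$$
The $f_\e$ converge in $L^1(P_0)$, so they are uniformly integrable. By \eqref{jac} the $f_\e^*$
are uniformly integrable on $Q$, and hence converge in $L^1(Q)$ as well. This proves the claim.

Lemma \ref{key} now gives $\liminf\e^{-1}B_\e(f_\e)\ge Kf(0)$. Therefore, by \eqref{Le},
\eqref{fatou} and Lemma \ref{limit},
\begin{equation}\label{last}
0\ \ge\ Kf(0)+\liminf\int_{\p'P_\e}f_\e\,d\sigma-\int_{P_0}a_0f\,dv\ \ge\ M(f)=\frac1mL_Q(\alpha).
\end{equation}
Since $Q$ is stable, $\alpha$ is affine. By \eqref{ruled} $f$ is affine, and being normalized it is
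zero. But then \eqref{base} and \eqref{norm} give $\int_{\p'P_\e}f_\e\,d\sigma\to1$, and the first
inequality in \eqref{last} reads $0\ge1$. This contradiction completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We claim that a labelled cone of dimension $m+1\ge2$ with rational labels has rational stable Reeb
fields with directions arbitrarily close to that of any given label, say $l_1$. For $m=1$ this
follows from Corollary \ref{segment}. For $m\ge2$ the facet $\{l_1=0\}$ has a rational stable Reeb
field by induction. Extend it to a rational linear function $\xi'$. By Theorem \ref{step},
$\xi'+Nl_1$ is stable for all large integers $N$, which proves the claim. Rational Reeb fields are
quasi-regular, so the theorem follows from Proposition \ref{exist}.
\end{proof}

\section{Sasaki metrics of constant scalar curvature}

In this section we prove Theorem \ref{pinch}. Let $\Vol(\xi)$ and $\Per(\xi)$ be the total masses
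of $dv$ on $P_\xi$ and of $d\sigma$ on $\p P_\xi$. By \eqref{proj} their derivatives in the
direction of a linear function $\ell$ are $-(m+1)\int\ell\,dv$ and $-m\int\ell\,d\sigma$. Hence, as
observed in \cite{Leg}, $\xi$ is a critical point of the scale invariant function
$$\mathcal E(\xi)=\Per(\xi)\Vol(\xi)^{-m/(m+1)}$$
if and only if $dv$ and $d\sigma$ have the same barycenter. This happens if and only if $A$ is
constant, and then $A=\Per(\xi)/\Vol(\xi)$.

\begin{proof}[Proof of Theorem \ref{pinch}]
The point $\gamma$ is interior to $\cC$, so the Reeb fields with $\xi(\gamma)=1$ form a bounded set.
For such $\xi$ we have $\gamma\in P_\xi$, and \eqref{polar} gives
\begin{equation}\label{euler}
m\Vol(\xi)=\sum_jl_j(\gamma)\,\sigma(F_j).
\end{equation}
Thus $\mathcal E\ge\frac m{m+1}\Vol^{1/(m+1)}$. Now $\Vol(\xi)$ is $m+1$ times the volume of
$\cC\cap\{\xi\le1\}$, which tends to infinity at the boundary of this set of Reeb fields. So
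$\mathcal E$ attains its minimum at some $\xi$, and for this $\xi$ the function $A$ is constant. By
\eqref{euler} we have $A\le1$, with equality only if $l_j(\gamma)=m$ for all $j$.

We now argue as Zhou and Zhu do in \cite{ZZ}. Let $f\in\Conv(P_\xi)$ be normalized at $\gamma$ and
non-zero. By \eqref{polar} and \eqref{radial},
$$0<(m+1)\int_{P_\xi}f\,dv\le\big(\max_jl_j(\gamma)\big)\int_{\p P_\xi}f\,d\sigma.$$
Hence $\int f\,d\sigma\ge\int f\,dv$, with strict inequality if all $l_j(\gamma)=m$. In either case
$L(f)>0$. So $\xi$ is stable, and Proposition \ref{exist} gives a solution of $R(u)=A$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The labels of the moment cone are $l_j=(h_j,p_j)$, where the $p_j$ are the primitive generators of
the rays of the fan of $M$. Apply Theorem \ref{main}, and Theorem \ref{pinch} with
$\gamma=(m/\min_jh_j,\,0)$.
\end{proof}

\section{Toric Sasaki manifolds without constant scalar curvature}

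In this section $m=2$, and we prove Theorem \ref{example}. We write $\langle f\rangle_v$ and
$\langle f\rangle_\sigma$ for the mean values of $f$ on $P_\xi$ and on $\p P_\xi$. Suppose that $\xi$
carries a toric Sasaki metric of constant scalar curvature. Then \eqref{parts} and approximation
by smooth convex functions give
\begin{equation}\label{nec}
\langle f\rangle_\sigma\ge\langle f\rangle_v\quad\text{for all piecewise affine convex $f$ on $P_\xi$},
\end{equation}
with equality for affine $f$. We show that on $S_c$ this fails for every $\xi$ when $c$ is large.

\begin{lemma}\label{polygon}
Let $P$ be a labelled polygon.
\begin{enumerate}
\item If $h\ge0$ is affine on $P$ with maximum $H>0$, and $0\le\lambda<H$, then
$\langle\max(h-\lambda,0)\rangle_v\ge(1-\lambda/H)^3H/3$.
\item If $dv$ and $d\sigma$ have the same barycenter, then two adjacent edges carry at most $11/12$
of the mass of $d\sigma$.
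\end{enumerate}
\end{lemma}

\begin{proof}
(1) Divide $P$ into triangles with a common vertex $w$ at which $h=H$. This shows
$\langle h\rangle_v\ge H/3$. The homothety with center $w$ and ratio $\rho=1-\lambda/H$ maps $P$
into itself and pulls back $h-\lambda$ to $\rho h$. The assertion follows.

(2) Let $h$ be the affine function equal to $0$ at the common vertex of the two edges and to $1$ at
their other ends. Then $h\ge0$ on $P$, and $P\cap\{h\le1\}$ is a triangle on which $h$ has mean $2/3$.
So $\mu=\langle h\rangle_v\ge2/3$, and $\max h\le3\mu$ by (1). If the other edges carry the fraction
$\theta$ of the mass, then $\mu=\langle h\rangle_\sigma\le\frac12+3\theta\mu$. Hence $\theta\ge1/12$.
\end{proof}

We use coordinates $(x_0,x_1,x_2)$ on $\g^*$. The section $x_0=1$ of the cone in Theorem
\ref{example} is an octagon $O_c$ with vertices
$$(\pm1,\pm s),\quad(\pm t,\pm1),\qquad s=\frac3{c-1},\quad t=\frac1{c-3}.$$
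Up to signs, the $2\times2$ minors of two adjacent normals include either $3$ and $c-1$, or $1$.
Since $3\nmid c-1$ the cone is good, and $S_c$ is well defined. The first four normals generate the
lattice of integer vectors with even sum of coordinates, and the other normals have odd sum. So the
normals generate $\Z^3$, and $S_c$ is simply connected by \cite{Ler2}.

With $dv=dx_1dx_2$, each vertical edge of $O_c$ has mass $2s$, each horizontal edge has mass $2t$,
and each of the four long edges has mass $(1-t)/(c-1)$. As $c\to\infty$ the octagon converges to the
square
$$O_\infty=\{|x_1|+|x_2|\le1\},$$
and $c\,d\sigma$ converges weakly to a measure $d\sigma_\infty$. This measure has mass $1$ spread
uniformly on each side, an atom of mass $6$ at each of $(\pm1,0)$, and an atom of mass $2$ at each
of $(0,\pm1)$. We treat this limit first.

\begin{lemma}\label{square}
Let $\xi=1-ax_1-bx_2$ with $|a|,|b|<1$, and put
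$$\Per=\int\xi^{-2}d\sigma_\infty,\qquad\Vol=\int_{O_\infty}\xi^{-3}dv.$$
Then the inequality
\begin{equation}\label{neclim}
\frac1{\Per}\int f\,\xi^{-3}d\sigma_\infty\ge\frac1{\Vol}\int_{O_\infty}f\,\xi^{-4}dv
\end{equation}
fails for at least one of the functions $f=\pm x_1,\ \pm x_2,\ |x_2|$.
\end{lemma}

\begin{proof}
The mean of $\xi^{-2}$ on a segment, and the mean of $\xi^{-3}$ on a triangle, is the reciprocal of
the product of the values of $\xi$ at the vertices. With $X=(1-a^2)^{-1}\ge1$ and
$Y=(1-b^2)^{-1}\ge1$ we obtain
$$\Vol=2XY,\qquad\tfrac14\Per=XY+3(2X^2-X)+(2Y^2-Y).$$
Suppose that \eqref{neclim} holds for $\pm x_1$ and $\pm x_2$. Then $(a,b)$ is a critical point of
$\Per\cdot\Vol^{-2/3}$. This means that $aE_1=bE_2=0$, where
\begin{align*}
E_1&=\tfrac14(3X\p_X-2)\Per=XY+24X^2-3X-4Y^2+2Y,\\
E_2&=\tfrac14(3Y\p_Y-2)\Per=XY+8Y^2-Y-12X^2+6X.
\end{align*}
Since $E_1+E_2=2XY+12X^2+3X+4Y^2+Y>0$, one of $a$ and $b$ is zero. If $b=0$ then
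$E_1=24X^2-2X-2>0$, and so $a=0$. If $a=0$ then $E_2=8Y^2-6>0$, and so $b=0$. Thus $\xi=1$. For
$f=|x_2|$ the left hand side of \eqref{neclim} is then $(2+4)/20=3/10$, and the right hand side
is $1/3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{example}]
Suppose that along a sequence $c\to\infty$ there are Reeb fields $\xi=\xi_c$ satisfying
\eqref{nec}. After scaling and reflections we have $\xi=1-a_cx_1-b_cx_2$ on $O_c$ with
$a_c,b_c\ge0$. Positivity gives $a_c,b_c<1$, and we may assume $(a_c,b_c)\to(a,b)$. We identify
$O_c$ with $P_\xi$ by $x\mapsto x/\xi(x)$. If $f$ is affine, or piecewise affine and convex, on
$O_c$, then $f/\xi$ has the same property on $P_\xi$. By \eqref{proj}, the mass of an edge of
$P_\xi$ is its mass in $O_c$ divided by the product of the values of $\xi$ at its ends. Put
$$p'=(1,-s),\quad p=(1,s),\quad q=(t,1),\quad q'=(-t,1),$$
and let $e_1=[p',p]$, $e_0=[p,q]$ and $e_2=[q,q']$. At the other four vertices $\xi$ tends to $1+a$
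or to $1+b$.

{\it Case 1: $a<1$ and $b<1$.} The functions $\xi_c$ converge uniformly to a function which is
positive near $O_\infty$. Passing to the limit in \eqref{nec} we obtain \eqref{neclim} for all five
functions. This contradicts Lemma \ref{square}.

{\it Case 2: exactly one of $a$ and $b$ equals $1$.} Suppose $a=1$. Then $\xi(p)$ and $\xi(p')$
tend to $0$, and $\xi$ has a positive lower bound at the other vertices. Hence the fraction of the
mass carried by $e_1$ tends to $1$. This contradicts Lemma \ref{polygon} (2). If $b=1$ the same
argument applies to $e_2$.

{\it Case 3: $a=b=1$.} Now $\xi$ tends to $0$ at $p',p,q,q'$. After multiplication by $c$, the
masses of $e_1,e_0,e_2$ are asymptotic to
$$\frac6{\xi(p')\xi(p)},\qquad\frac1{\xi(p)\xi(q)},\qquad\frac2{\xi(q)\xi(q')},$$
and the other edges have mass $O(1/\xi(p')+1/\xi(q'))$. So the fraction carried by
$e_1\cup e_0\cup e_2$ tends to $1$. Moreover
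\begin{equation}\label{gap}
c\,\xi(p')=c\,\xi(p)+6+o(1),\qquad c\,\xi(q')=c\,\xi(q)+2+o(1).
\end{equation}
Suppose that $c\,\xi(p)\to0$ along a subsequence. Then $\xi(p)/\xi(q')\to0$ by \eqref{gap}, so $e_2$
is negligible compared with $e_0$. The fraction carried by $e_1\cup e_0$ then tends to $1$, contrary
to Lemma \ref{polygon} (2). In the same way $c\,\xi(q)\to0$ is impossible.

Thus $c\,\xi(p)$ and $c\,\xi(q)$ have a positive lower bound. Consider
$$h=\frac{c-(c-3)x_1-(c-1)x_2}{c\,\xi},$$
which is a non-negative affine function on $P_\xi$. It vanishes at $p$ and $q$, and
$$h(p')=\frac6{c\,\xi(p')},\qquad h(q')=\frac2{c\,\xi(q')}.$$
By \eqref{gap} there is a constant $\lambda<1$ such that $h\le\lambda$ on $e_1\cup e_0\cup e_2$ for
large $c$. At the other four vertices $h$ tends to $1$. The convex function $f=\max(h-\lambda,0)$ is
therefore uniformly bounded and vanishes on the three edges, so $\langle f\rangle_\sigma\to0$. On the
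other hand $\liminf\langle f\rangle_v\ge(1-\lambda)^3/3$ by Lemma \ref{polygon} (1). This contradicts
\eqref{nec}, and the proof is complete.
\end{proof}

\section{Appendix}

We prove Proposition \ref{exist}. For toric manifolds the corresponding result is a known
consequence of \cite{CC}, see \cite{Leg2}. We follow Donaldson's continuity method (\cite{Do05}).
The deep ingredient is the following transverse version of the estimates of Chen and Cheng.

\begin{theorem}[He \cite{He}, Theorem 2]\label{He}
Let $S$ be a compact Sasaki manifold of dimension $2m+1$ with contact form $\eta$ and transverse
K\"ahler form $\omega$. Let $\phi$ be a smooth basic function with $\sup\phi=0$ and
$\omega_\phi=\omega+i\p_B\overline\p_B\phi>0$. Suppose that the transverse scalar curvature of
$\omega_\phi$ is bounded in absolute value by $\Lambda$, and that
$$\int_S\log\frac{\omega_\phi^m}{\omega^m}\ \omega_\phi^m\wedge\eta\le\Lambda.$$
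Then $C^{-1}\omega\le\omega_\phi\le C\omega$ and $\|\phi\|_{C^{3,\alpha}}\le C$, where $C$ depends
only on $\Lambda$, on $\alpha\in(0,1)$ and on the background structure.
\end{theorem}

Let $P=P_\xi$ be stable, and fix an interior point $x_0$. There is $\delta>0$ such that
\begin{equation}\label{uniform}
L(f)\ge\delta\int_{\p P}f\,d\sigma\qquad\text{for all $f\in\Conv(P)$ normalized at $x_0$.}
\end{equation}
Otherwise there are normalized $f_k$ with $\int_{\p P}f_k\,d\sigma=1$ and $\limsup L(f_k)\le0$. A limit
$f$ given by Lemma \ref{compact} satisfies $\int_{\p P}f\,d\sigma\le1\le\int_PAf\,dv$. So $f$ is not
zero, hence not affine, and $L(f)\le0$. This contradicts stability.

We take the structure with symplectic potential $u^0=\sum_jl_j\log l_j$ as the background. For any
symplectic potential $u$, the difference of the Legendre transforms of $u$ and $u^0$ is, up to a fixed
positive factor, a smooth invariant transverse K\"ahler potential $\phi$ on $S$. Every invariant
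potential arises in this way (\cite{Gui}, \cite{MSY}, \cite{LST}). Consider the equations
\begin{equation}\label{path}
R(u)=A_t:=(1-t)R(u^0)+tA,\qquad0\le t\le1.
\end{equation}
The functional $L_t(f)=\int_{\p P}f\,d\sigma-\int_PA_tf\,dv$ vanishes on affine functions. In terms of
$\phi$, equation \eqref{path} prescribes the transverse scalar curvature as a smooth function of the
moment map of $\omega_\phi$.

The set of $t$ for which \eqref{path} is solvable contains $0$, and it is open. Indeed, the
linearization at a solution is a non-zero multiple of the transverse Lichnerowicz operator on
invariant functions. This operator is transversely elliptic and self-adjoint, and its kernel consists
of the affine functions of the moment map. By \cite{El} and the implicit function theorem, for nearby
$t$ we can solve \eqref{path} up to an affine function. That function is zero, because $R(u)-A_t$ is
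orthogonal to all affine functions by \eqref{parts}.

It remains to prove closedness on $[t_0,1]$ for each $t_0>0$. Let $u$ solve \eqref{path} with
$t\ge t_0$, and normalize it at $x_0$. By \eqref{parts} we have $L_t(u)=m\Vol(\xi)$ and
$L_0(u)\ge0$. Since $L_t=(1-t)L_0+tL$, \eqref{uniform} gives $\int_{\p P}u\,d\sigma\le C$. The total
variation of a non-negative convex function on a segment is at most the sum of its values at the ends.
Applying this on lines parallel to the axes we get
\begin{equation}\label{grad}
\int_P|\nabla u|\,dv\le C.
\end{equation}
By the concavity of $\log\det$ and \eqref{parts},
\begin{equation}\label{logdet}
\int_P\log\frac{\det(u^0_{ij})}{\det(u_{ij})}\,dv\le\int_P\Big(\sum_{i,j}u^{ij}u^0_{ij}-m\Big)dv
=L_t(u^0)-m\Vol(\xi)\le C.
\end{equation}
Further, for $y$ in the interior of $P$ we have
\begin{align*}
\log\det(u^0_{ij})(y)&=-\sum_j\log l_j(y)+O(1),\\
(y-x_0)\cdot\nabla u^0(y)&=-\sum_jl_j(x_0)\log l_j(y)+O(1).
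\end{align*}
Thus $\log\det(u^0_{ij})$ is integrable and is at most $C(1+|\nabla u^0|)$. Up to a constant factor,
the integral in Theorem \ref{He} equals
$$\int_P\big(\log\det(u^0_{ij})(y(x))-\log\det(u_{ij})(x)\big)\,dv(x),
\qquad\nabla u^0(y(x))=\nabla u(x).$$
It is bounded above by \eqref{grad} and \eqref{logdet}. The scalar curvature is bounded by
\eqref{path}. So Theorem \ref{He} applies to $\phi-\sup\phi$. The moment map involves only first
derivatives of $\phi$, and hence the Schauder estimates in foliation charts give uniform bounds on all
derivatives. This proves closedness. Therefore \eqref{path} is solvable at $t=1$, which proves
Proposition \ref{exist}.

\end{document}
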